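\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{itheo}{Theorem}
\newtheorem{icor}[itheo]{Corollary}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\cO{\mathcal O}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\m{\mathfrak m}\def\fa{\mathfrak a}\def\fr{\mathfrak r}
\def\bR{\mathbf R}\def\cR{\mathcal R}\def\rb{\bar\rho}
\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\Iw{\mathrm{Iw}}\def\ur{\mathrm{ur}}
\def\Spec{\operatorname{Spec}}\def\Supp{\operatorname{Supp}}\def\Hom{\operatorname{Hom}}
\title[A converse to the Ribet--Bella\"iche lemma]{Congruences between cusp forms of level one and endoscopic sums: a converse to the Ribet--Bella\"iche lemma.}
\author{Claude}
\date{Autonomous unpublished manuscript}
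\begin{document}
\begin{abstract}
We determine when a sum of any number of symplectic cuspidal representations of level one is congruent, modulo a large prime, to a cuspidal representation of level one with the same weights. Under a large image hypothesis, this happens if and only if a graph defined by the Selmer groups of the pairwise tensor products is connected. It follows that such congruences can be glued together from congruences with two summands. We also compute the congruence number of the sum.
\end{abstract}
\maketitle

\section{Introduction.}

Fix $d\geq1$ and cuspidal automorphic representations $\pi_i$ of $\mathrm{PGL}_{n_i}$ over $\Q$, for $1\le i\le d$. We assume that they are self-dual, unramified at every prime, and regular algebraic with weights in $\frac12+\Z$, in the terminology of \cite{CL,CR}. We call such representations \emph{symplectic of level one}; the $n_i$ are even. We assume that no two of the $\pi_i$ have a weight in common. We write $w/2$ for the largest weight and set
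$$n=n_1+\dots+n_d,\qquad \psi=\pi_1\boxplus\dots\boxplus\pi_d .$$

Fix also a prime $p$ and an isomorphism $\mathbb C\simeq\overline\Q_p$. Let $\rho_i:G_\Q\to\mathrm{GSp}_{n_i}(\overline\Z_p)$ be the Galois representation of $\pi_i$, twisted so that its multiplier is $\varepsilon^{1-n}$, where $\varepsilon$ is the cyclotomic character (see \cite[\S2.1]{BLGGT} and \cite{BC}). It is unramified outside $p$ and crystalline at $p$. Put $\rb=\rb_1\oplus\dots\oplus\rb_d$. A sum of symplectic representations of level one is \emph{congruent to $\psi$} if it has the same weights as $\psi$ and its semisimplified residual representation, with the same normalization, is $\rb$.

By diagonalizing the Kneser operator $\mathrm T_2$ on even lattices of dimension $25$, M\'egarban\'e \cite{Meg} found cuspidal representations congruent to such sums. In his notation, for instance,
$$D_{23,15,7}(\ell)\equiv D_{23,7}(\ell)+\ell^4D_{15}(\ell)\pmod{2^5\cdot3\cdot61}$$
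for all primes $\ell$. Thus $\Delta_{23,15,7}$ is congruent to $\Delta_{23,7}\boxplus\Delta_{15}$ for $p=61$. Our aim is to decide, in every rank and every weight, when a congruence of this kind exists.

We assume throughout that:
\begin{enumerate}
\item[(L)] $p>2w+2$, and $\rb(G_{\Q(\zeta_p)})$ is conjugate to $\prod_i\Sp_{n_i}(k_i)$ for some finite fields $k_i$ of characteristic $p$.
\end{enumerate}
When the $\pi_i$ come from elliptic modular forms, (L) holds for all but finitely many $p$ by \cite{Rib75}. Let $V_{ij}=\Hom(\rb_j,\rb_i)$. Let $H^1_f(\Q,V_{ij})$ be the group of extensions of $\rb_j$ by $\rb_i$ which are unramified outside $p$ and Fontaine--Laffaille at $p$. The \emph{Selmer graph} $\mathrm S_\psi(p)$ has vertices $1,\dots,d$, and an edge between $i\ne j$ when $H^1_f(\Q,V_{ij})\neq0$.

Suppose that a cusp form with irreducible Galois representation is congruent to $\psi$. Then $\mathrm S_\psi(p)$ is connected: this is the lemma of Ribet \cite{Rib76} when $d=2$, and of Bella\"iche \cite{Bel} in general. In the other direction, reducible representations can be lifted to irreducible ones if auxiliary ramification is allowed \cite{FKP}. Automorphy lifting for residually reducible representations is due to Skinner--Wiles \cite{SW} in rank $2$; see also Dotto--Thorne \cite{DT}. In higher rank, the theorems of Thorne \cite{Th15} and Allen--Newton--Thorne \cite{ANT} need a Steinberg place, which excludes level one. The theorems of Berger--Klosin \cite{BK} take congruences and bounds on Selmer groups as input. For Yoshida lifts, congruences are deduced from $L$-values in \cite{BDS}.

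Our main result is the converse of the Ribet--Bella\"iche lemma, with no change of level or weight.

\begin{itheo}\label{A}
Assume \emph{(L)}. There is a cuspidal representation of $\mathrm{PGL}_n$, symplectic of level one, which is congruent to $\psi$ if and only if $\mathrm S_\psi(p)$ is connected.
\end{itheo}

No condition is imposed on the dimensions of the Selmer groups, or on the cup and Massey products between them.

The proof starts from the patched deformation ring of $\rb$ over an auxiliary CM field. In \S\ref{31} and \S\ref{32} we show that Taylor--Wiles primes make its equations generic: they become sums, with independent coefficients, over the paths of the complete graph on $\{1,\dots,d\}$. In \S\ref{33} we deduce that the unramified components are indexed by the partitions of $\{1,\dots,d\}$. In \S\ref{34} we prove that they are all automorphic, by merging two blocks at a time. Each step raises the level at one place by a parity argument and lowers it again by the method of Taylor \cite{Tay}. We return to $\Q$ in \S\ref{4}.

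A first application is a statement about automorphic forms alone. It follows from Theorem~\ref{A} applied to $\psi$ and to each $\pi_i\boxplus\pi_j$.

\begin{icor}
Assume \emph{(L)}. Join $i$ to $j$ when $\pi_i\boxplus\pi_j$ is congruent to a cuspidal representation. Then $\psi$ is congruent to a cuspidal representation if and only if the resulting graph is connected.
\end{icor}

A second application measures all the congruences of $\psi$ together. Let $\cO$ be the ring of integers of a sufficiently large finite extension $E$ of $\Q_p$. Let $\mathbb T$ be the $\cO$-algebra generated by the Hecke eigenvalues at the primes $\ell\neq p$, viewed as functions on the finite set of sums congruent to $\psi$. Let $\eta_\psi\subset\cO$ be the ideal of those $a$ such that $a$ times the characteristic function of $\psi$ lies in $\mathbb T$.

\begin{itheo}\label{B}
Assume \emph{(L)}. The Bloch--Kato Selmer groups below are finite, and
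$$|\cO/\eta_\psi|=\prod_i\big|H^1_f(\Q,\mathfrak{sp}(\rho_i)\otimes E/\cO)\big|\cdot\prod_{i<j}\big|H^1_f(\Q,\Hom(\rho_j,\rho_i)\otimes E/\cO)\big| .$$
\end{itheo}

We do not treat small primes, or residual constituents which are not self-dual, such as the characters in Harder's congruence. We do not relate the Selmer groups to $L$-values. We use the multiplicity formula for generic parameters of unitary groups \cite{Mok,KMSW}, and so we rely on the same results on the twisted trace formula as those works.

\section{Preliminary results and notation.}

We write $\varpi$ for a uniformizer of $\cO$ and $k$ for its residue field, and we enlarge $E$ whenever this is convenient. Since $w\geq n-1$, we have $p>2n$. Put $\mathsf S=\prod_i\Sp_{n_i}(k_i)$, and let $\Gamma=\{\pm1\}^d$ be its centre. An \emph{edge} is a pair $e=\{i,j\}$ with $i\neq j$. We identify it with the character $\gamma\mapsto\gamma_i\gamma_j$ of $\Gamma$.

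\subsection{The auxiliary field and the deformation rings.}\label{21}

\begin{lem}\label{image}
\begin{enumerate}
\item[$(i)$] The $\mathsf S$-modules $V_{ij}$, $i\ne j$, are absolutely simple.
\item[$(ii)$] Some $h\in\mathsf S$ has $n$ distinct eigenvalues and fixes a nonzero vector in every nonzero $\mathsf S$-submodule of $\bigoplus_i\mathfrak{gl}_{n_i}(k)$.
\item[$(iii)$] Some element of $G_\Q$ has scalar image under $\rb$ and nontrivial image under $\bar\varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Part $(i)$ is clear. For $(ii)$, take $h$ in the diagonal torus of $\prod\Sp_{n_i}(\F_p)$. The simple constituents are symmetric squares, primitive exterior squares and trivial modules, and each of them has the weight zero. For $(iii)$, note that $\rb_i(\sigma)$ normalizes $\Sp_{n_i}(k_i)$, so lies in $k^\times\mathrm{GSp}_{n_i}(k_i)$. Hence $\rb(\sigma^2)\in\bar\varepsilon(\sigma)^{1-n}\mathsf S$. Choose $\sigma$ with $\bar\varepsilon(\sigma)^2\neq1$ and correct $\sigma^2$ by an element of $G_{\Q(\zeta_p)}$.
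\end{proof}

Choose primes $q_1,\dots,q_5$ which split completely in $\Q(\rb,\zeta_p)$. Let $C\subset\Q(\zeta_{q_1\cdots q_5})$ be a cyclic field of degree $p$ ramified at all five. Choose two further primes $l,l'\equiv3\bmod4$, different from $p$, such that $p$ splits in $\Q(\sqrt{-l})$. Set
$$F^+=C(\sqrt{ll'}),\qquad F=F^+(\sqrt{-l}).$$
The CM extension $F/F^+$ is unramified at all finite places and split above $p$, and $[F^+:\Q]$ is even. As $F$ is unramified at $p$, it is linearly disjoint from $\Q(\rb,\zeta_{p^\infty})$. So Lemma~\ref{image} remains true over $F$. Since $\mathsf S$ is perfect, $\rb(G_{F(\zeta_{p^N})})=\mathsf S$ for all $N\geq 1$.

\begin{lem}\label{large}
The classes in $H^1(F,V_{ij})$ which are trivial above $p$ and unramified elsewhere form a space of dimension at least $3n_in_j$.
\end{lem}
\begin{proof}
Consider the classes over $\Q$ which are trivial at $p$ and unramified outside $q_1,\dots,q_5$. By the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT}, they form a space of dimension at least $(5-2)n_in_j$. They become unramified over $C$. Restriction to $F$ is injective because $V_{ij}^{G_F}=0$.
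\end{proof}

Fix a place $v_0$ of $F^+$ above a prime $q$ which splits completely in $F(\rb,\zeta_p)$. At a split place of $F^+$ we always choose one of the two places of $F$ above it. A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of split places $v\nmid pq$ of norm $1\bmod p^N$, such that $\rb(\mathrm{Frob}_v)$ has distinct eigenvalues, together with a choice $\alpha_v$ of one of these eigenvalues. Let $\Delta_v$ be the largest $p$-quotient of the multiplicative group of the residue field at $v$, and let $\Delta_Q=\prod_v\Delta_v$.

Extend $\rb|_{G_F}$ to $\bar r:G_{F^+}\to\mathcal G_n(k)$, with multiplier $\varepsilon^{1-n}$, as in \cite[\S2.1]{CHT}. It is Schur. Its adjoint representation decomposes under $\Gamma$ as
$$\g=\g_0\oplus\bigoplus_e\g_e,\qquad \g_0=\bigoplus_i\mathfrak{gl}_{n_i}(k),\qquad\g_{\{i,j\}}=\mathrm{Ind}_F^{F^+}V_{ij}.$$
Let $R_Q$ be the universal ring for the deformations of $\bar r$ with multiplier $\varepsilon^{1-n}$ which satisfy the following conditions. They are Fontaine--Laffaille above $p$ and arbitrary at $v_0$. At $v\in Q$ they are the sum of an unramified representation and a character lifting $\alpha_v$. They are unramified elsewhere.

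The group $\Gamma$ acts on $R_Q$ by conjugation. The ring $R_Q^\Gamma$ is an $\cO[\Delta_Q]$-algebra, and it is topologically generated by the coefficients of characteristic polynomials \cite[Proposition 3.2]{ANT}. As $p$ is odd, we can choose the universal lifting $r$ to be equivariant. Its diagonal blocks then have invariant entries, and its block $(i,j)$ has entries of character $\{i,j\}$.

Let $R_0=\cO[[\Phi-1,\Sigma-1]]/(\Phi\Sigma-\Sigma^q\Phi)$ be the lifting ring at $v_0$, and let $Y=\Spec R_0$. The lifting $r$ makes $R_Q$ an equivariant $R_0$-algebra. Fix distinct $p$-th roots of unity $\zeta_1,\dots,\zeta_n$. The superscripts $\ur$, $1$, $\chi$ on an $R_0$-algebra or a $Y$-scheme denote respectively the conditions
$$\Sigma=1,\qquad\det(T-\Sigma)=(T-1)^n,\qquad\det(T-\Sigma)=\prod_a(T-\zeta_a).$$
The last two agree modulo $\varpi$. For a partition $P$ of $\{1,\dots,d\}$, let $Y_P\subset Y$ be the locus where $\Phi$ and $\Sigma$ are block diagonal for $P$. Put $m_P=\sum_{I\in P}(\sum_{i\in I}n_i)^2$.

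\begin{prop}\label{local}
The irreducible components of $Y_P^1$ and $Y_P^\chi$ have dimension $1+m_P$ and, for $E$ large, are geometrically irreducible. Each component of $Y_P^\chi$ contains the whole special fibre. The formally smooth scheme $Y_P^{\ur}$ is a component of $Y_P^1$, and it is the only one through the generic point of its special fibre.
\end{prop}
\begin{proof}
As a set, $Y_P^\chi$ is the union, over the distributions of the $\zeta_a$ among the blocks, of the products of the analogous spaces for the blocks. Likewise $Y_P^1$ is a single such product. Now apply \cite[Proposition 3.1]{Tay} and \cite[Lemma 3.3]{BLGHT}.
\end{proof}

\subsection{Automorphic forms on the definite unitary group.}

Let $G/F^+$ be the unitary group of the form $\sum_{a=1}^n x_a\bar x_a$. We use algebraic modular forms over $\cO$ whose weight is given by $\psi$, as in \cite[\S3.3]{CHT}. The level is the standard hyperspecial subgroup outside $Q\cup\{v_0\}$. At $v\in Q$ it consists of the matrices whose last row is $(0,\dots,0,a)$ modulo $v$, with $a$ trivial in $\Delta_v$. At $v_0$ we make one of four choices:
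\begin{itemize}
\item the group $K=\GL_n(\Z_q)$;
\item its parahoric subgroup $K'$ of type $(n-1,1)$;
\item its Iwahori subgroup $\Iw$;
\item the group $\Iw$ with the character $\chi$ given by the $\zeta_a$.
\end{itemize}
We localize at the maximal ideal of $\rb$ and, for $v\in Q$, at the eigenvalue $\alpha_v$ of the operator $\mathrm{diag}(1,\dots,1,\varpi_v)$. We write $S_Q(*)$ for the result, where $*\in\{K,K',\Iw,\chi\}$. The group $G(F^+)$ has no element of order $p$, because $[F(\zeta_p):F]>n$. So no auxiliary level is needed.

\begin{prop}\label{forms}
\begin{enumerate}
\item[$(i)$] Let $\sigma$ be an automorphic representation contributing to $S_Q(*)$. Its base change is an isobaric sum of cuspidal representations which are tempered at the finite places. It has multiplicity one and is determined by its Galois representation.
\item[$(ii)$] The ring $R_Q^\Gamma$ acts on $S_Q(*)$, through the condition $\ur,1,1,\chi$ respectively. The module $S_Q(*)$ is free over $\cO[\Delta_Q]$, with coinvariants $S_\emptyset(*)$. Moreover $S_Q(\Iw)/\varpi=S_Q(\chi)/\varpi$.
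\item[$(iii)$] For each character of $\Delta_Q$, there is an eigenform in $S_Q(K)\otimes\overline\Q_p$ with this character whose Galois representation is a direct sum of liftings of the $\rb_i$.
\end{enumerate}
\end{prop}
\begin{proof}
$(i)$ The base change exists by \cite[Corollaire 5.3]{Lab}. A non-cuspidal discrete summand would give two constituents of $\rb$ which differ by $\bar\varepsilon$, and (L) excludes this. Temperedness and local--global compatibility are in \cite{Car} and \cite[Theorem 2.1.1]{BLGGT}. The rest is \cite[Theorem 1.7.1]{KMSW}, since $\sigma$ is spherical at the inert places.

$(ii)$ The Galois representation of $\sigma$ has a self-dual lattice over some extension of $\cO$. Its reduction is Schur, hence semisimple, so it gives a point of $R_Q$. The Hecke algebra is reduced and $R_Q^\Gamma$ is generated by characteristic polynomials, so we get the action, as in \cite[\S4]{Th15}. The other assertions are the usual properties of Taylor--Wiles levels \cite[\S3]{CHT}, \cite[\S\S5--6]{Th12}. Their proofs do not use the irreducibility of $\rb$.

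$(iii)$ Apply \cite[Theorem 4.4.1]{BLGGT} to each $\rb_i|_{G_F}$. This theorem gives an automorphic lifting on prescribed components of the local lifting rings at finitely many split places, unramified elsewhere. It requires $p>2(n_i+1)$, irreducibility over $F(\zeta_p)$ and potential diagonalizability, all of which hold. We prescribe $\rho_i$ above $p$, and the given inertial character on the $\alpha_v$-line at $v\in Q$.

The sum of the resulting representations is a generic parameter for $G$ with component group $\Gamma$. By \cite[Theorem 1.7.1]{KMSW} it occurs if the product of the local characters of $\Gamma$ is trivial. As the $n_i$ are even, these characters do not depend on the Whittaker datum, and they are trivial on spherical representations. They are also trivial at split places. The real places all give the same character, and their number is even. (A similar device is used in \cite{AT}.)
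\end{proof}

\subsection{Duality and neighbour operators at $v_0$.}

Let $a_1,\dots,a_n$ be the eigenvalues of $\Phi$, and put $\delta=\prod_{b\ne c}(a_b-qa_c)\in R_0^\Gamma$. The next lemma is the analogue for $\GL_n$ of a computation of Ribet \cite{Rib84}.

\begin{lem}\label{dual}
The modules $S_Q(K)$ and $S_Q(K')$ carry perfect $\cO[\Delta_Q]$-bilinear pairings for which $R_Q^\Gamma$ is self-adjoint. There is a map $\iota:S_Q(K)^n\to S_Q(K')$, given by double cosets at $v_0$, such that $\iota^*\iota$ is a matrix over $R_0^\Gamma$ whose determinant is a unit times $\delta$.
\end{lem}
\begin{proof}
The automorphism $g\mapsto{}^tg^{-1}$ of $G$ is defined over $F^+$. It takes the coefficient lattice to its dual, since this lattice is irreducible modulo $\varpi$. Compose it with translation by $\mathrm{diag}(1,\dots,1,\varpi_v)^{\pm1}$ at the places of non-maximal level. It then preserves the level, and we use it to twist the usual pairing on the finite set of double cosets. The twisted pairing is perfect because the stabilizers have order prime to $p$. Adjunction is induced by an anti-involution which preserves the level and fixes diagonal matrices. So the Hecke and diamond operators are self-adjoint, and the pairing restricts to our localizations. Then $\sum_{a\in\Delta_Q}\langle af,f'\rangle a^{-1}$ is the required pairing.

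At $v_0$, forms of level $K$ are functions of a lattice $L$. Forms of level $K'$ are functions of a pair $L_0\supset L_1$ of index $q$. The twist replaces lattices by their duals. Put
$$(\iota_0f)(L_0,L_1)=f(L_1),\qquad (U\varphi)(L_0,L_1)=\sum_{L_0/L_2\ \mathrm{cyclic}}\varphi(L_1,L_2).$$
Then $U$ is self-adjoint and $(\iota_0^*\varphi)(L)=\sum_{L'}\varphi(L,L')$. Take $\iota=(U^j\iota_0)_{0\le j<n}$. The entry $(i,j)$ of $\iota^*\iota$ is $T(i+j+1)$, where $T(m)$ sums over the sublattices with quotient $\Z/q^m$. By \cite[III.2, V.3]{Mac}, up to inverting all the $a_b$,
$$T(m)=\sum_ba_b^m\prod_{c\ne b}\frac{a_b-q^{-1}a_c}{a_b-a_c}.$$
The determinant of this Hankel matrix is $\pm\prod_ba_b\prod_{b\neq c}(a_b-q^{-1}a_c)$.
\end{proof}

\section{Determination of the deformation ring over $F$.}

\subsection{The choice of Taylor--Wiles primes.}\label{31}

Let $A$ be the quotient of $R_Q$ by the ideal generated by the maximal ideal of $R_Q^\Gamma$. It is a finite $k$-algebra with $A^\Gamma=k$. It does not depend on $Q$, since the characters at $v\in Q$ take invariant values and so become unramified over $A$. Let $A_e$ be the part of $A$ of character $e$. Let $r_A$ be the lifting over $A$, and $\rho_A$ its restriction to $G_F$. Through $r_A$, the group $G_{F^+}$ acts on the algebra
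$$\h=\mathrm M_n(A)^\Gamma=\g_0\oplus\fr,\qquad\fr=\bigoplus_e\g_e\otimes A_e .$$
Here $\fr$ is a nilpotent ideal, because $A_eA_e=0$.

\begin{lem}\label{socle}
Every simple quotient of the $G_F$-module $\h$ is a quotient of $\h/\fr=\g_0$.
\end{lem}
\begin{proof}
Let $\lambda$ be the quotient map. Suppose that $\lambda(\fr^m)\neq0$ and $\lambda(\fr^{m+1})=0$ for some $m\geq1$. The normal $p$-subgroup $\rho_A(\ker\rb)$ acts trivially on the quotient. So $\lambda(\nu x-x\nu)=0$ for $\nu$ in this subgroup and $x\in\h$. Let $\mathcal N\subset\fr/\fr^2$ be the span of the elements $\nu-1$. Then
$$\lambda([y,x])=0\qquad(y\in\mathcal N,\ x\in\fr^{m-1}).$$
As $\mathcal N$ is stable under $\Gamma$, it is the sum of its parts $\mathcal N_e$.

The block $(i,j)$ of $\fr/\fr^2$ is $V_{ij}\otimes U^\vee$, where $U\subset H^1(F,V_{ij})$ is the part of the tangent space of $A$ of character $\{i,j\}$. We have $H^1(\rb(G_F),V_{ij})=0$, since a central element acts by $-1$. So $U$ restricts injectively to $\ker\rb$. By Lemma~\ref{image}$(i)$, $\mathcal N_{\{i,j\}}$ therefore surjects onto the block $(i,j)$, and likewise onto the block $(j,i)$.

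Suppose that $m\geq2$. Take distinct $i,j,c$, an element $x\in\fr^{m-1}$ in the block $(c,j)$, and $y\in\mathcal N_{\{i,c\}}$. Then $[y,x]=y_{ic}x$. These products span $\fr^m/\fr^{m+1}$, which is a contradiction.

Suppose that $m=1$. For $y\in\mathcal N_{\{i,j\}}$ and $x\in\mathfrak{gl}_{n_i}$ we have $\lambda(xy_{ij})=\lambda(y_{ji}x)$. Let $s\in\Sp_{n_i}(k_i)$. Apply this identity to the pair $(s,y)$ and to the pair $(1,sys^{-1})$. We get $\lambda(y_{ji}(s-s^{-1}))=0$. Choosing $s$ with $s-s^{-1}$ invertible gives $\lambda(\fr)=0$, again a contradiction.
\end{proof}

Let $G_S$ be the Galois group over $F^+$ of the maximal extension of $F$ unramified outside $p$ and $v_0$. Put $g=\dim H^1(G_S,\h^\vee(1))$. Let $v$ be a Taylor--Wiles place. The $\mathrm{Frob}_v$-coinvariants of $\h^\vee(1)$ have one coordinate for each eigenvalue of $\rb(\mathrm{Frob}_v)$. For a class $\kappa$, write $\kappa_v$ for the $\alpha_v$-coordinate of $\kappa(\mathrm{Frob}_v)$.

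\begin{prop}\label{TW}
For every $N\geq1$ there is a Taylor--Wiles set $Q_N$ of level $N$, with $g$ elements, such that $\kappa\mapsto(\kappa_v)_{v\in Q_N}$ is injective on $H^1(G_S,\h^\vee(1))$.
\end{prop}
\begin{proof}
It suffices to find, for each $\kappa\neq0$, infinitely many $v$ with $\kappa_v\ne0$. Let $L=F(\rho_A,\zeta_{p^N})$. The subgroup of $\mathrm{Gal}(L/F)$ on which $\rb$ is scalar is nilpotent. Its prime-to-$p$ part is normal in $\mathrm{Gal}(L/F^+)$. It acts on $\h^\vee(1)$ through $\bar\varepsilon$, which is nontrivial on it by Lemma~\ref{image}$(iii)$. Hence $H^j(\mathrm{Gal}(L/F^+),\h^\vee(1))=0$ for all $j$, and $\kappa|_{G_L}\neq0$.

By Lemma~\ref{socle}, the span of $\kappa(G_L)$ contains a nonzero submodule of $\g_0^\vee(1)$. Choose $\sigma\in G_{F(\zeta_{p^N})}$ with $\rb(\sigma)=h$. By Lemma~\ref{image}$(ii)$, there is an eigenvalue $\alpha$ of $h$ such that the $\alpha$-coordinate is not identically zero on $\kappa(G_L)$. So the $\alpha$-coordinate of $\kappa(\nu\sigma)=\kappa(\nu)+\kappa(\sigma)$ is nonzero for some $\nu\in G_L$. We conclude by Chebotarev's theorem.
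\end{proof}

\subsection{The path equations.}\label{32}

Take $Q=Q_N$. For $M\in\{\g_0,\g_e,\h\}$, let $Z(M)$ be the space of cocycles with values in $M$ which vanish on the decomposition group at $v_0$ and are tangent to the other local conditions. For $\h$, tangency is taken at $r_A$. Let $r_e$ be the dimension of the dual Selmer group of $\g_e$, with no condition at $v_0$. It does not depend on $Q$, because $\g_e$ has no local cohomology at the places of $Q$.

\begin{lem}\label{count}
We have $\dim Z(\g_0)=\dim Z(\h)=g$, and $\dim Z(\g_e)=r_e\geq\dim\g_e+2$.
\end{lem}
\begin{proof}
Neither $M$ nor $M^\vee(1)$ has invariants. By the Greenberg--Wiles formula, $\dim Z(M)$ is the dimension of the dual Selmer group plus $\sum_{v\neq v_0}(\dim L_v-h^0_v)$. Here $L_v$ is the local condition and $h^0_v$ the dimension of the local invariants.

The Hodge--Tate weights are distinct. So by \cite[\S2.4.1]{CHT} the places above $p$ contribute $[F^+:\Q]\sum_i\binom{n_i}2$ for $\g_0$ and $[F^+:\Q]\,n_in_j$ for $\g_e$. The real places contribute the opposite amounts. The Fontaine--Laffaille ring is formally smooth, so the same cancellation holds for $\h$.

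A place of $Q$ contributes $1$ for $\g_0$ and $\h$, and $0$ for $\g_e$. The dual condition there is that $\kappa$ be unramified with $\kappa_v=0$. So the dual Selmer group of $\h$ vanishes by Proposition~\ref{TW}. That of $\g_0$ injects into it. The inequality follows from Lemma~\ref{large}, since $3n_in_j-\dim\g_e\geq2$.
\end{proof}

By the lemma, there is an equivariant surjection
$$B=R_0[[z,(u_e)_e]]\longrightarrow R_Q$$
which is bijective on relative tangent spaces. Here $z$ consists of $g-\dim\g_0$ invariant variables, and $u_e$ consists of $r_e-\dim\g_e\geq2$ variables of character $e$.

The \emph{$e$-variables}, for $e=\{i,j\}$, are the $u_e$ together with the entries of the blocks $(i,j)$ and $(j,i)$ of $\Phi$ and $\Sigma$. A \emph{path monomial} for $e$ is obtained by choosing a simple path from $i$ to $j$ and multiplying one variable for each of its edges. Let $\mathcal M_e$ be the finite set of these monomials. They generate the part $B_e$ of character $e$ over $B^\Gamma$. Indeed, a multigraph whose only vertices of odd degree are $i$ and $j$ contains a path between them.

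\begin{prop}\label{model}
Let $b=\sum_er_e|\mathcal M_e|$. There is an equivariant surjection onto $R_Q[[t_1,\dots,t_b]]$ from a ring
$$\bR=B[[H]]/(F_e)_e,\qquad F_e=\sum_{\mu\in\mathcal M_e}(c_\mu+H_\mu)\,\mu .$$
Here $H_\mu$ is a column of $r_e$ new invariant variables. The $c_\mu$ are columns of Teichm\"uller representatives, and $c_\mu=0$ when $\mu$ is one of the $u_e$. The surjection respects the lifting at $v_0$ up to conjugation.
\end{prop}
\begin{proof}
\emph{The number of relations.} We use the obstruction argument of \cite[Corollary 2.2.12, Lemma 2.3.4]{CHT}, one character of $\Gamma$ at a time. Let $B'\to R_Q$ be an equivariant small extension, with $B'$ a quotient of $B$, whose kernel has nontrivial character. Local liftings to $B'$ exist above $p$ by smoothness, and at $v_0$ because $B'$ is an $R_0$-algebra. They exist at $v\in Q$ because the representation there is a sum of characters with values in $R_Q^\Gamma=B'^\Gamma$. So the obstruction lies in the dual of the part of the dual Selmer group with that character. Therefore the kernel of $B\to R_Q$ is generated by invariant elements and by columns $f_e\in B_e^{r_e}$. By minimality, $f_e$ has no linear term in $u_e$ modulo $\varpi$.

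\emph{The Jacobian map.} Let $\partial:B\to A$ be an equivariant $R_0$-derivation, and let $x\in\h$. Let $\partial_x$ be the derivation which equals $\partial$ on $z$ and $u$, and equals infinitesimal conjugation by $x$ on $\Phi$ and $\Sigma$. Consider
$$\Theta(\partial,x)=(\partial_xf_e)_e\in\bigoplus_eA_e^{r_e}.$$
The source of $\Theta$ has dimension $g+\sum_er_e\dim A_e$.

On an invariant element, $\partial_x$ is the derivative at the closed point along a vector in the $z$-directions. Such a vector is tangent to $R_Q$, so $\partial_x$ kills the invariant relations. If $\Theta(\partial,x)=0$, then $\partial_x$ is thus a derivation of $R_Q$. It gives a cocycle which agrees at $v_0$ with the coboundary of $x$. The difference lies in $Z(\h)$, and it determines $(\partial,x)$ by universality and the vanishing of the invariants of $\h$. So $\dim\ker\Theta\leq g$, and $\Theta$ is surjective.

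\emph{The normal form.} We now argue as in Mather's proof that infinitesimal stability implies stability. By Nakayama's lemma over $B^\Gamma$, every element of $\bigoplus B_e^{r_e}$ is, modulo the ideal $(f)$, of the form $(\partial_xf_e)_e$ with $\partial$ and $x$ now defined over $B$. Consider the unfolding $f_e+\sum_{\mu\in\mathcal M_e} t_\mu\mu$, with $b$ parameters. Suppose that, after earlier changes, it agrees with $f$ modulo $(t)^m$. We remove its terms of degree $m$ in $t$ by translating $z$ and $u$, conjugating $(\Phi,\Sigma)$ and changing the generators of the ideal. These changes are equivariant and trivial modulo $(t)^m$, so they converge. We obtain
$$B[[t]]\big/\big(f_e+\textstyle\sum t_\mu\mu\big)_e\simeq(B/(f))[[t]].$$
Finally write $f_e=\sum(c_\mu+c'_\mu)\mu$ with $c'_\mu$ in the maximal ideal of $B^\Gamma$, and put $H_\mu=t_\mu+c'_\mu$.
\end{proof}

There are finitely many possibilities for the $c_\mu$. Passing to a subsequence of the $Q_N$, we assume that $\bR$ does not depend on $N$.

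\subsection{The irreducible components.}\label{33}

Put $X=\Spec\bR$ and $D=1+g+b$. For $x\in X$, join $i$ to $j$ when some $\{i,j\}$-variable is nonzero at $x$. Let $P(x)$ be the partition of $\{1,\dots,d\}$ into the connected components of this graph. The inertia group of $x$ in $\Gamma$ consists of the elements which are constant on each block of $P(x)$.

For a partition $P$, an edge is \emph{inner} if it lies in a block, and \emph{crossing} otherwise. Let $X_P$ be the closed subscheme defined by the variables of the crossing edges. The equations $F_e$ for crossing $e$ vanish on it identically. Let $X_P^\circ\subset X_P$ be the open subset where $P(x)=P$.

\begin{prop}\label{comp}
The morphism $X_P^\circ\to Y_P$ is regular and surjective. Let $\mathcal C$ be an irreducible component of $Y_P^1$ or $Y_P^\chi$. The inverse image of $\mathcal C$ in $X_P^\circ$ is irreducible, and its closure $Z(P,\mathcal C)$ has dimension $D$. Consequently the $Z(P,\mathcal C)$ are the irreducible components of $X^1$ and of $X^\chi$.
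\end{prop}
\begin{proof}
If there is no inner edge, then $X_P$ is a power series space over $Y_P$ and everything is clear. We assume that there is one.

At a point of $X_P^\circ$, each inner edge $e$ has a nonzero path monomial $\mu$, and $F_e=0$ can be solved for $H_\mu$. So $X_P$ is a completion of a $Y_P$-scheme of finite type which is smooth along this locus. Regularity follows by excellence.

Let $\mathcal C=\Spec\Lambda$, with its reduced structure, and let $X'=X_P\times_{Y_P}\mathcal C$. Write $H_e$ for the matrix of the coefficients $H_\mu$ of the variables $u_e$. Choose a nonzero vector $v_e$ over $k$ in the space of the $u_e$, for each inner $e$. Over the closed point of $\mathcal C$, set $z=0$ and $u_e=\tau v_e$. Then
$$F_e/\tau=H_ev_e+\tau\cdot(\text{terms not involving the matrices }H_{e'}).$$
So the equations $F_e/\tau=0$ define a power series space $T_v\subset X'$ over $k[[\tau]]$. Its locus $\tau\neq0$ lies in $X_P^\circ$ and maps to the closed point of $Y_P$. Surjectivity follows by flatness.

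Consider a section $\Spec k[[\tau]]\to T_v$. At its generic point, the completed local ring of $X'$ is a power series ring over the $\m_\Lambda$-adic completion of $\Lambda((\tau))$. This is a domain, as one sees from the Gauss extension of a discrete valuation of $\Lambda$ centred at $\m_\Lambda$. Since $T_v$ is irreducible, one and the same component $Z_v$ of $X'$ passes through all these points, and no other component does. Its dimension is
$$1+m_P+(g-\dim\g_0)+b-\sum_{e\ \mathrm{inner}}\dim\g_e=D.$$

Now let $Z$ be any component of $X'$ which meets $X_P^\circ$. By flatness it dominates $\mathcal C$. Choose a point $x$ of $Z\cap X_P^\circ$ over the regular locus of $\mathcal C$, given by a local homomorphism to a complete discrete valuation ring $\cO'$. Enlarging $E$, we may assume that $\cO'$ has residue field $k$. Choose $v$ so that, whenever $u_e(x)\ne0$, the vector $v_e$ is not proportional to the reduction of a primitive multiple of $u_e(x)$. Lift $v_e$ to $\cO'$. There are then linear forms $\theta_e$ over $\cO'$ with $\theta_e(u_e(x))=0$ and $\theta_e(v_e)=1$.

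Keep the other coordinates of $x$ fixed, and put
$$u_e=u_e(x)+\tau v_e,\qquad H_e=H_e(x)+y_e\theta_e,$$
with new columns of variables $y_e$. The equations become $\tau(y_e+G_e(\tau))=0$, where $G_e$ has entries in the maximal ideal of $\cO'[[\tau]]$. This family is the union of two irreducible pieces, $\tau=0$ and $y=-G(\tau)$. The first contains $x$. The two pieces meet at a point $x'$ with the same $e$-variables as $x$ and the same image in $\mathcal C$. Both $x$ and $x'$ are regular points of $X'$, so $Z$ contains both pieces. The reduction of the second piece modulo $\m_{\cO'}$ is a section of $T_v$. Hence $Z=Z_v$.

Each $u_e$ has at least two coordinates, so there are at least three directions for $v_e$. Thus one $v$ serves for any two given components, and they coincide.
\end{proof}

\begin{lem}\label{rigid}
Let $P$ refine $P'$. Let $\lambda\in Y_P^1$, and let $x$ be a generic point of its fibre in $X_P^\circ$. Suppose that $a\neq qa'$ whenever $a,a'$ are eigenvalues of $\Phi(\lambda)$ in different blocks of $P'$. Then $X=X_{P'}$, as schemes, near $x$.
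\end{lem}
\begin{proof}
Let $\mathfrak n$ be the ideal of $X_{P'}$. By Nakayama's lemma it suffices to show that $\mathfrak n\otimes\kappa(x)=0$. This space is spanned by the variables $\Phi',\Sigma',u'$ of the edges crossing $P'$. They satisfy the linearized equations.

On each block of $P$, the matrices $\Phi(\lambda)$ and $\Sigma(\lambda)$ can be triangularized together. In the linearization of $\Phi\Sigma=\Sigma^q\Phi$, the operator applied to $\Sigma'$ therefore has eigenvalues $a-qa'\neq0$. So $\Sigma'$ is a linear function of $\Phi'$.

For each crossing edge $e$ there remain $r_e$ unknowns and the $r_e$ equations $F_e$. The matrix of this square system is the sum of two matrices. The first is block diagonal, and its entries are the coefficients $H_\mu$ of these unknowns. The second does not involve those coefficients. They are free variables on $X_P$ and $x$ is generic in its fibre, so the determinant is nonzero at $x$.
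\end{proof}

We write $Z_P=Z(P,Y_P^{\ur})$.

\begin{prop}\label{reduced}
The scheme $X^{\ur}$ is reduced. Its irreducible components are the $Z_P$, and each is stable under $\Gamma$.
\end{prop}
\begin{proof}
The components are given by Proposition~\ref{comp}, and they have dimension $D$. The scheme $X^{\ur}$ is cut out by $\sum r_e$ equations in a regular scheme of dimension $D+\sum r_e$, so it is Cohen--Macaulay. It is regular at the generic point of $Z_P$, by Proposition~\ref{comp} and Lemma~\ref{rigid} with $P'=P$.
\end{proof}

\subsection{The support of the patched modules.}\label{34}

We patch the modules $S_{Q_N}(*)[[t]]$ as in \cite[\S4]{Tay}, with the $t_j$ in the role of framing variables. Let $S_\infty=\cO[[s_1,\dots,s_g,t_1,\dots,t_b]]$, with augmentation ideal $\fa$. We obtain a homomorphism $S_\infty\to\bR^\Gamma$ and an equivariant surjection $\bR/\fa\to R_\emptyset$. We also obtain $\bR^\Gamma$-modules $M(*)$, finite free over $S_\infty$, such that
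$$M(*)/\fa=S_\emptyset(*),\qquad M(\Iw)/\varpi=M(\chi)/\varpi .$$
Modulo any given open ideal of $S_\infty$, the $M(*)$ agree with the $S_{Q_N}(*)[[t]]$ for some large $N$. The local conditions at $v_0$, the double coset operators at $v_0$ and Lemma~\ref{dual} all pass to the limit. The modules $M(K)$ and $M(K')$ are direct summands of $M(\Iw)$, as the indices are prime to $p$.

We write $\Supp M(*)$ for the inverse image in $X$ of the support of $M(*)$. Since $\dim S_\infty=D$, it is a union of irreducible components of $X^{\ur}$, $X^1$ or $X^\chi$, according to the level.

\begin{lem}\label{one}
Let $x\in X^{\ur}\cap\Supp M(\Iw)$ be a point of characteristic zero where $\fa$ vanishes. At the image of $x$ in $\Spec\bR^\Gamma$, the completion of $M(K)$ is free of rank one over the completion $\widehat S$ of $S_\infty$ at $\fa$. Near $x$, the modules $M(K)$ and $M(\Iw)$ have the same support, and $\iota$ is an isomorphism.

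In particular, suppose that $Z_P\subset\Supp M(\Iw)$. Then at the generic point of $Z_P/\Gamma$ the module $M(K)$ has length one and $\iota$ is an isomorphism.
\end{lem}
\begin{proof}
We may assume that all eigenforms in $S_\emptyset(\Iw)$ are defined over $E$. By Proposition~\ref{forms}$(i)$, the point $x$ comes from a single automorphic representation $\sigma$, of multiplicity one. Its component $\sigma_{v_0}$ is tempered, and it is unramified by local--global compatibility. So $\sigma_{v_0}^K$ is a line which generates $\sigma_{v_0}^{\Iw}$. Moreover $\dim\sigma_{v_0}^{K'}=n$ and $\delta(x)\neq0$. The first assertions follow from Nakayama's lemma and Lemma~\ref{dual}.

If $Z_P\subset\Supp M(\Iw)$, then $Z_P$ is finite over $\Spec S_\infty$ and has the same dimension. So it contains such a point $x$. There $M(K)$ is cyclic, and the local ring of its support is a domain. This gives the last assertion.
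\end{proof}

\begin{prop}\label{support}
For every partition $P$, we have $Z_P\subset\Supp M(K)$.
\end{prop}
\begin{proof}
\emph{First step: the finest partition $P_0$.} Let $\mathfrak j\subset\bR^\Gamma$ be the ideal of invariants vanishing on $X_{P_0}$. It kills the eigenforms of Proposition~\ref{forms}$(iii)$. So the zeroth Fitting ideal of $S_{Q_N}(K)[[t]]/\mathfrak j$ over $\cO[\Delta_{Q_N}][[t]]$ vanishes at every character of $\Delta_{Q_N}$, and hence is zero. Fitting ideals commute with base change, so that of $M(K)/\mathfrak j$ over $S_\infty$ is zero too. Thus $\Supp M(K)\cap X_{P_0}$ has dimension $D$, and it must be $Z_{P_0}$.

Now suppose that $Z_P\subset\Supp M(K)$. Let $P'$ be obtained by merging two blocks $I,J$ of $P$. It remains to prove the assertion for $P'$.

\emph{Second step: raising the level.} Take a point of $Y_P^{\ur}(\cO)$ where $\Phi$ is diagonal with distinct eigenvalues. Choose it so that exactly one relation $a=qa'$ holds, with $a$ in the block $I$ and $a'$ in the block $J$. There $\delta$ is a regular parameter. Let $\lambda$ be the generic point of the component of $\{\delta=0\}$ through this point. Let $x$ be a generic point of the fibre of $\lambda$ in $X_P^\circ$. By Proposition~\ref{comp}, the local ring of $Z_P$ at $x$ is a discrete valuation ring with uniformizer $\delta$. The same holds for $Z_P/\Gamma$ at the image $\mathfrak d$ of $x$, because the quotient map is \'etale at $x$.

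Suppose that $Z_P$ is the only component of $\Supp M(K')$ through $x$. Complete at $\mathfrak d$. Then $M(K)^n$ and $M(K')$ become finite free modules over the completion of $S_\infty$ at the height one prime below $\mathfrak d$. Their pairings remain perfect, since $\bR^\Gamma$ is self-adjoint. By Lemma~\ref{one}, the map $\iota$ is injective with cokernel of finite length. Its adjoint has a cokernel of the same length. So the cokernel of $\iota^*\iota$ has even length as an $\bR^\Gamma_{\mathfrak d}$-module. On the other hand, $\det(\iota^*\iota)$ is a unit times $\delta$ and $M(K)$ has generic length one. So this length is $\mathrm{ord}_{\mathfrak d}(\delta)=1$, a contradiction.

Hence $\Supp M(\Iw)$ has another component through $x$. Its partition is coarser than $P$, and by Lemma~\ref{rigid} it refines $P'$. Near $\lambda$, no relation $a=qa'$ holds inside a block of $P$. Since $\Phi(\log\Sigma)\Phi^{-1}=q\log\Sigma$, the only component of $Y_P^1$ through $\lambda$ is $Y_P^{\ur}$. So the new component is $Z(P',\mathcal C)$ for some component $\mathcal C$ of $Y_{P'}^1$.

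\emph{Third step: lowering the level.} The component $\mathcal C$ is stable under unramified twists of the blocks. So it contains a point of characteristic $p$ where different blocks of $P'$ have no common eigenvalue. Let $x'$ be a generic point of the fibre of this point in $X_{P'}^\circ$. Then $x'\in\Supp M(\Iw)$, and therefore $x'\in\Supp M(\chi)$. By Lemma~\ref{rigid}, a component of $\Supp M(\chi)$ through $x'$ has the form $Z(P',\mathcal C')$. By Propositions~\ref{local} and \ref{comp}, it contains the whole special fibre of $X_{P'}^\circ\cap X^\chi$. So $\Supp M(\Iw)$ contains this special fibre as well.

Take now a generic point of the fibre of $X_{P'}^\circ$ above the generic point of $Y_{P'}^{\ur}/\varpi$. By Lemma~\ref{rigid} and Proposition~\ref{local}, the only component of $X^1$ through it is $Z_{P'}$. Hence $Z_{P'}\subset\Supp M(\Iw)$, and we conclude by Lemma~\ref{one}.
\end{proof}

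\subsection{Results obtained.}

\begin{theo}\label{overF}
The ring $R=R_\emptyset^{\ur}$ is finite over $\cO$, and $R[1/p]$ is reduced. Every $\overline\Q_p$-point of $R$ comes from an automorphic representation of $G$.
\end{theo}
\begin{proof}
By Propositions~\ref{reduced} and \ref{support}, the ring $(\bR^{\ur})^\Gamma$ acts faithfully on $M(K)$. So $\Spec R$ lies in the support of $M(K)/\fa=S_\emptyset(K)$. This gives finiteness and automorphy.

Let $x$ be a point of $\Spec R[1/p]$. By Lemma~\ref{one} and faithfulness, the completed local ring of $(\bR^{\ur})^\Gamma$ below $x$ is $\widehat S$. So only one component of $X^{\ur}$ passes through $x$, and it must be $Z_{P(x)}$. Since $X^{\ur}$ is reduced, the inertia group of $x$ acts trivially near $x$. Therefore $X^{\ur}\to X^{\ur}/\Gamma$ is \'etale at $x$. It follows that $\bR^{\ur}/\fa$ is reduced at $x$, and so is its quotient $R$.
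\end{proof}

\section{Applications.}\label{4}

\subsection{The deformation ring over $\Q$.}

Let $\cR$ be the universal ring for the deformations of $\rb:G_\Q\to\mathrm{GSp}_n(k)$ with multiplier $\varepsilon^{1-n}$ which are unramified outside $p$ and Fontaine--Laffaille at $p$. The group $\Gamma$ acts on it. Symplectic deformations are the same as $\mathcal G_n$-valued deformations of $G_\Q\times\Z/2$. So the proof of \cite[Proposition 3.2]{ANT} shows that $\cR^\Gamma$ is generated by characteristic polynomials.

The condition at $p$ is formally smooth \cite[\S5]{Boo}. In the Greenberg--Wiles formula, the contributions of $p$ and $\infty$ are $\pm n_i^2/4$ for $\mathfrak{sp}_{n_i}$ and $\pm n_in_j/2$ for $V_{ij}$, and they cancel. Thus there is a minimal equivariant presentation
\begin{equation}\label{pres}
\cR=\cO[[z,(\xi_e)_e]]/(f_0,(f_e)_e).
\end{equation}
Here $z$ and $f_0$ are invariant columns of the same length. For $e=\{i,j\}$, the columns $\xi_e$ and $f_e$ have character $e$ and length $\dim H^1_f(\Q,V_{ij})$. For a point $x$ of $\Spec\cR$ we define $P(x)$ as before, using the $\xi_e$.

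\begin{prop}\label{overQ}
The ring $\cR$ is a reduced complete intersection, finite and flat over $\cO$. The $\Gamma$-orbits of its $\overline\Q_p$-points correspond bijectively to the sums congruent to $\psi$. The summands of the sum attached to $x$ are indexed by the blocks of $P(x)$. In particular $\cR^\Gamma=\mathbb T$.
\end{prop}
\begin{proof}
Restriction to $F$ gives a homomorphism $R\to\cR$. Modulo a prime of $\cR$ containing $\m_R$, the universal representation has finite image, so its characteristic polynomials are constant. This prime lies over the maximal ideal of $\cR^\Gamma$, so it is maximal. Hence $\cR$ is finite over $R$, and so over $\cO$. By \eqref{pres} it is a flat complete intersection. Restriction is injective on tangent spaces in characteristic zero, so $\cR$ is reduced by Theorem~\ref{overF}.

Let $x$ be a $\overline\Q_p$-point. Its representation is a sum $\bigoplus_{I\in P(x)}\rho_I$. We claim that each $\rho_I$ is irreducible. Indeed, let $W$ be a saturated stable sublattice. The reductions of $W$ and $W^\perp$ have no common constituent, so the lattice is $W\oplus W^\perp$. Then $x$ is fixed by the corresponding element of $\Gamma$, and so the constituents of $W$ form a union of blocks. By (L) and Clifford theory, $\rho_I$ stays irreducible over $F$.

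By Theorem~\ref{overF} for the family $(\pi_i)_{i\in I}$, the representation $\rho_I$ is automorphic over $F$. It is automorphic over $\Q$ by soluble descent \cite[Lemma 2.2.2]{BLGGT}. The corresponding cuspidal representation is symplectic of level one by local--global compatibility.

Conversely, the Galois representation of a sum congruent to $\psi$ is symplectic. It has a self-dual lattice over some extension of $\cO$. The reduction of this lattice is semisimple by the argument above, so it gives a point of $\cR$. Finally, the characteristic polynomials determine both the $\Gamma$-orbit and, by strong multiplicity one, the isobaric sum.
\end{proof}

\subsection{The connectedness criterion.}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{overQ}, the cuspidal representations congruent to $\psi$ correspond to the points $x$ of characteristic zero for which $P(x)$ has one block. If there is such a point, then $\mathrm S_\psi(p)$ is connected.

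Conversely, suppose that $\mathrm S_\psi(p)$ is connected. Introduce a column $t_0$ and square matrices $t_e$ of invariant variables, and set
$$\widetilde\cR=\cO[[z,\xi,t]]/(f_0+t_0,\ (f_e+t_e\xi_e)_e).$$
Since $\widetilde\cR/(t)=\cR$, this ring is a complete intersection, finite and flat over $\cO[[t]]$.

For each edge $e$ of $\mathrm S_\psi(p)$ choose a nonzero vector $v_e$ over $k$. Over $k[[\tau]]$, put $z=0$ and $\xi_e=\tau v_e$. The presentation is minimal, so $f_0$ and the $f_e$ become divisible by $\tau^2$. We can therefore choose $t_0$ and the $t_e$, with entries in $\tau k[[\tau]]$, so that the equations hold. Let $Z$ be an irreducible component of $\Spec\widetilde\cR$ through this $k[[\tau]]$-point. For no edge $e$ of $\mathrm S_\psi(p)$ does $\xi_e$ vanish identically on $Z$.

By finite flatness, $Z$ surjects onto $\Spec\cO[[t]]$. So it contains a point $x$ of $\Spec\cR[1/p]$. As $\cR[1/p]$ is reduced, $\widetilde\cR$ is \'etale over $\cO[[t]]$ at $x$. The inertia group of $x$ in $\Gamma$ therefore acts trivially near $x$, and hence on $Z$. So $\xi_e$ vanishes on $Z$ for every edge $e$ crossing $P(x)$. It follows that no edge of $\mathrm S_\psi(p)$ crosses $P(x)$. The graph is connected, so $P(x)$ has one block.
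\end{proof}

\subsection{Congruence numbers.}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $x:\cR\to\cO$ be the point defined by $\psi$, and let $\mathfrak p$ be its kernel. The ring $\cR$ is a reduced finite flat complete intersection. So by \cite[Theorem 5.3]{DDT},
$$|\cO/x(\mathrm{Ann}\,\mathfrak p)|=|\mathfrak p/\mathfrak p^2|<\infty.$$
The ideal $\mathrm{Ann}\,\mathfrak p$ consists of the multiples of the idempotent of $x$ which lie in $\cR$. This idempotent is fixed by $\Gamma$. So $\mathrm{Ann}\,\mathfrak p\subset\cR^\Gamma=\mathbb T$, and $x(\mathrm{Ann}\,\mathfrak p)=\eta_\psi$.

The Pontryagin dual of $\mathfrak p/\mathfrak p^2$ is the Selmer group of $\mathfrak{sp}(\bigoplus\rho_i)\otimes E/\cO$. By smoothness, its local condition at $p$ is divisible, so it is the condition of Bloch and Kato. The formula now follows from the decomposition
$$\mathfrak{sp}\Big(\bigoplus_i\rho_i\Big)=\bigoplus_i\mathfrak{sp}(\rho_i)\oplus\bigoplus_{i<j}\Hom(\rho_j,\rho_i).\qedhere$$
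\end{proof}

\end{document}
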